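\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\DeclareMathOperator{\Perf}{Perf}
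\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cl}{cl}

\title{A derived Torelli theorem for K3 surfaces of type II}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a derived Torelli theorem for two classes of degenerate complex K3 surfaces: normal surfaces with a simple elliptic point, and unions of two rational surfaces along an elliptic curve. This extends the theorem of Mukai and Orlov to surfaces with non-canonical singularities, including surfaces that cannot be smoothed. In the normal case we classify all normal Fourier-Mukai partners and show that they are finite in number.
\end{abstract}

\maketitle
\setcounter{secnumdepth}{1}
\setcounter{tocdepth}{1}
\tableofcontents

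\section{Introduction}

When two varieties have equivalent derived categories, the canonical bundle controls how far they can be from isomorphic. If it is ample or anti-ample, a smooth projective variety can be reconstructed from its derived category, by a theorem of Bondal and Orlov \cite{BO}. If it is trivial, reconstruction can fail, and one asks instead for a complete invariant of the category. The model answer is the derived Torelli theorem of Mukai and Orlov \cite{Mu,Or1}: two smooth projective K3 surfaces are derived equivalent exactly when their Mukai lattices are Hodge isometric. It is a basic ingredient in the classification of Fourier-Mukai partners of smooth surfaces, and in the proof that there are only finitely many \cite{BM1,Kaw}.

Less is known for singular varieties. The reconstruction theorem holds for Gorenstein varieties \cite{Ba}, and integral projective curves are determined by their perfect complexes \cite{Sp}. For singular K3 surfaces, equivalences can be obtained from the relative transforms of Bridgeland and Maciocia \cite{BM2}, by restricting to a fiber of a smooth K3-fibered threefold. Degenerations of derived equivalent K3 surfaces are studied in \cite{HT}, and Hodge-theoretic invariants of singular varieties are extracted from perfect complexes in \cite{Ko}. To our knowledge, however, no criterion for derived equivalence has been found once the singularities are worse than rational double points. The classical proof realizes a partner as a moduli space of sheaves. In the singular case this space parametrizes sheaves that need not be perfect, and there may be no smoothing with which to study it.

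We give such a criterion for the following surfaces. Let $V$ be a smooth projective rational surface and $E\in|-K_V|$ a smooth elliptic curve. A \emph{type II surface} is a projective surface $X$ of one of two kinds.
\begin{enumerate}
\item \emph{The normal case.} Here $E^2=-e<0$, and $X$ is obtained by contracting $E$ to a point. These are the normal projective surfaces with $\omega_X\cong\cO_X$ and $H^1(X,\cO_X)=0$ whose only singularity is a simple elliptic point of degree $e$.
\item \emph{The reducible case.} Here $E$ is also an anticanonical curve on a second smooth rational surface $V'$, with $N_{E/V}\otimes N_{E/V'}\cong\cO_E$, and $X=V\cup_E V'$. These are Friedman's stable K3 surfaces of type II \cite{Fr}.
\end{enumerate}
In the two cases respectively, put
\[
M_X=E^\perp\subset\Pic V,\qquad
M_X=\frac{\{(c',c)\in\Pic V'\oplus\Pic V: c'\cdot E=c\cdot E\}}{\ZZ(-E,E)}.
\]
Let $J_X=\Pic^0E$. Restriction to $E$ defines the \emph{period} $\varphi_X:M_X\to J_X$, by $c\mapsto c|_E$ and $(c',c)\mapsto c|_E-c'|_E$ respectively. The \emph{Mukai lattice} is $\Lambda_X=U\oplus M_X$, where $U$ is the hyperbolic plane, and we extend $\varphi_X$ by zero on $U$.

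In the reducible case $\Lambda_X$ is unimodular of signature $(2,18)$. In the normal case it has signature $(2,9+e)$, and its discriminant group $\Pic V/(M_X+\ZZ E)$ is identified with $\ZZ/e$ by intersecting with $E$. So surfaces with isometric Mukai lattices are of the same kind and the same degree. An isometry is called \emph{admissible} if it acts on $\ZZ/e$ by $\pm1$. In the reducible case all isometries are admissible.

\begin{introthm}\label{thmA}
Let $X$ and $Y$ be type II surfaces. Then $\Perf X\cong\Perf Y$ if and only if there are an admissible isometry $g:\Lambda_X\to\Lambda_Y$ and an isomorphism of elliptic curves $\alpha:J_X\to J_Y$ with $\varphi_Y\circ g=\alpha\circ\varphi_X$.
\end{introthm}

\noindent In the normal case this describes all normal partners of $X$.

\begin{introthm}\label{thmB}
Let $e\geq1$.
\begin{enumerate}
\item Let $X$ be a normal type II surface of degree $e$. Every normal projective variety $Y$ with $\Perf Y\cong\Perf X$ is a normal type II surface of degree $e$, and there are finitely many such $Y$ up to isomorphism.
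\item There are non-isomorphic normal type II surfaces $X$ and $Y$ of degree $e$ and Picard number one with $\Perf X\cong\Perf Y$.
\end{enumerate}
\end{introthm}

A simple elliptic point of degree $e\geq10$ is not smoothable \cite{Pi}. In that range the equivalences in (2) are therefore not limits of equivalences between smooth K3 surfaces.

The paper has two further parts. The first collects what we need about derived categories: invariants coming from topological K-theory, and Seidel's directed categories \cite{Se}. The second contains the proofs, which use no moduli spaces. We show that $\Perf X$ is determined by a finite sequence of spherical objects on $E$, taken up to mutation. Mutations turn out to realize the whole stable orthogonal group of $\Lambda_X$, up to orientation, and this produces the equivalences. In the other direction, topological K-theory gives the isometry and the singularity category shows that it is admissible.

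Several ideas come from earlier work. Encoding a rational surface and its noncommutative deformations by objects on an anticanonical curve goes back to \cite{BP,AKO}; see also \cite{HK}. The gluing of categories is as in \cite{KL}, and a lattice-theoretic version of it for Tyurin degenerations appears in \cite{GT}.

\subsection{Conventions}
We work over $\CC$. Varieties are integral, and equivalences are exact and $\CC$-linear. The categories $\Perf X$ of perfect complexes and $\Db(X)$ of bounded coherent complexes carry their usual dg enhancements. Pullbacks and restrictions of complexes are derived. Elements of $U\oplus M$ are written $(r,c,s)$ with $r,s\in\ZZ$ and $c\in M$, and the pairing is
\[
\langle(r,c,s),(r_1,c_1,s_1)\rangle=c\cdot c_1-rs_1-r_1s .
\]
We identify $\Pic^0E$ with the subgroup of $K_0(E)$ of classes of rank and degree zero.

\section{Derived categories and their invariants}

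This section is preparatory. We first record the invariants that an equivalence preserves, and then attach a category to a sequence of objects on an elliptic curve.

\subsection{Invariants of Equivalences}

\begin{lemma}[{\cite[Corollary 9.13]{LO}, \cite[Section 2]{Sp}}]\label{lem:FM}
Let $X$ and $Y$ be reduced projective schemes without isolated points. Every equivalence $\Perf X\cong\Perf Y$ is of Fourier-Mukai type, and in particular lifts to the dg enhancements. If $X$ and $Y$ are integral, it extends to an equivalence $\Db(X)\cong\Db(Y)$.
\end{lemma}

Blanc \cite{Bl} attaches to a dg category $\cC$ functorial groups $\Ktop_i(\cC)$, together with a Chern character to periodic cyclic homology. Composing with the projection to cyclic homology gives a natural map
\[
p:\Ktop_0(\cC)\to HP_0(\cC)\to HC_{-2}(\cC).
\]
When $\cC$ is proper, $\Ktop_0(\cC)$ also carries a canonical Euler form \cite[Lemma 5.2]{Pe}. For surfaces these invariants have the following description. See also \cite{Ko} for their use on singular varieties.

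\begin{lemma}[{\cite[Theorem 1.1]{Bl}, \cite[Lemma 5.2]{Pe}, \cite{We}}]\label{lem:top}
Let $X$ be a reduced projective surface. Then $\Ktop_*(\Perf X)$ is the topological K-theory $\Ktop_*(X)$, compatibly with pullback, and the Euler form is $(v,w)\mapsto\int\ch(v)^\vee\ch(w)\cap\td(X)$. Moreover $HC_{-2}(\Perf X)=H^2(X,\cO_X)$, and $p$ is the first Chern class followed by $H^2(X,\ZZ)\to H^2(X,\cO_X)$.
\end{lemma}

\subsection{Directed Categories}
Let $E$ be an elliptic curve. An object $S\in\Db(E)$ is \emph{spherical} if $\RHom(S,S)\cong\CC\oplus\CC[-1]$. By Atiyah's classification \cite{At}, the spherical objects are the shifts of stable sheaves. Every class in $K_0(E)$ with coprime rank and degree is the class of a spherical object, unique up to even shift.

\begin{definition}
Let $\cA$ be a pretriangulated dg category and $\rho:\cA\to\Db(E)$ a dg functor. A full exceptional collection $(A_1,\dots,A_m)$ in $\cA$ is \emph{adapted} to $\rho$ if each $\rho A_i$ is spherical and
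\[
\rho:\RHom(A_i,A_j)\to\RHom(\rho A_i,\rho A_j)
\]
is a quasi-isomorphism for all $i<j$.
\end{definition}

Given spherical objects $\mathbf S=(S_1,\dots,S_m)$, the \emph{directed category} on $\mathbf S$ has morphism complexes $\RHom(S_i,S_j)$ for $i<j$, scalars for $i=j$, and zero for $i>j$. Its category of twisted complexes $\cA(\mathbf S)$ has a tautological functor to $\Db(E)$ and an adapted collection. Up to quasi-equivalence these depend only on the isomorphism classes of the $S_i$ \cite[Section 5]{Se}. Let
\[
\cK(\mathbf S)\subset\cA(\mathbf S)
\]
be the full subcategory of objects that map to zero in $\Db(E)$. It does not change if an autoequivalence of $\Db(E)$ is applied to all the $S_i$. The next lemma is due to Seidel, and we include the short argument.

\begin{lemma}\label{lem:mutation}
If $(A_1,\dots,A_m)$ is adapted to $\rho$, then $\ker\rho\cong\cK(\rho A_1,\dots,\rho A_m)$. Any collection obtained from an adapted one by mutations and shifts is adapted.
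\end{lemma}
\begin{proof}
The full subcategory on the $A_i$ is quasi-equivalent to its directed part, and $\rho$ maps the latter quasi-equivalently to the directed category on the $\rho A_i$. This gives the first statement.

The statement on shifts is clear. Consider the left mutation $(L,A)$ of an adjacent pair $(A,B)$, where $L=\cone(\RHom(A,B)\otimes A\to B)$. Put $S=\rho A$ and $S'=\rho B$. Then $\rho L$ is the spherical twist $T_SS'$, so it is spherical. The condition on morphisms from earlier objects to $L$, and from $L$ to objects after $B$, follows from the five lemma. It remains to treat $\RHom(L,A)=\RHom(A,B)^\vee[-1]$. In $\Db(E)$ we have a triangle
\[
\RHom(S',S)\to\RHom(S,S')^\vee\otimes\RHom(S,S)\to\RHom(T_SS',S)[1].
\]
By Serre duality, the first map becomes a quasi-isomorphism after projecting $\RHom(S,S)$ to its degree one part. Hence the second map restricts to a quasi-isomorphism on $\RHom(S,S')^\vee\otimes\mathrm{id}_S$, which is the required condition. Right mutations are treated dually.
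\end{proof}

\begin{remark}\label{rem:numerical}
On $K_0(\cA)$, a left mutation replaces adjacent basis vectors $(a,b)$ by $(b-\chi(a,b)a,\,a)$. We call two exceptional bases \emph{mutation equivalent} if they are related by these moves, their inverses, and changes of sign. The moves commute with isometries of $\chi$, and each of them lifts to exceptional collections.
\end{remark}

\section{Derived Torelli for type II surfaces}

We begin with three preliminaries. The first recovers the Mukai lattice and the period from $\Perf X$, the second shows that the resulting isometries are admissible, and the third writes $\Perf X$ in the form $\cK(\mathbf S)$. The proofs of Theorems \ref{thmA} and \ref{thmB} follow.

To treat both kinds of surface together, let $V'$ denote the singular point of $X$ in the normal case. In either case $X$ is the pushout in the square
\begin{center}
\begin{tikzcd}
E \arrow[r] \arrow[d] & V \arrow[d,"\pi"] \\
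V' \arrow[r,"\pi'"] & X.
\end{tikzcd}
\end{center}
We write $q:E\to X$ for the diagonal map, and $F'|_E$ for pullback along $E\to V'$. There is a triangle
\begin{equation}\label{eq:ideal}
\bR\pi_*\cO_V(-E)\to\cO_X\to\pi'_*\cO_{V'}.
\end{equation}
This is clear in the reducible case. In the normal case it follows from Grauert-Riemenschneider vanishing, because $\cO_V(-E)=\omega_V$. Equivalently, $\cO_X$ is the fiber of $\pi'_*\cO_{V'}\oplus\bR\pi_*\cO_V\to\bR q_*\cO_E$.

\subsection{Preliminaries: The Mukai lattice}
On the group $\mathsf K=K_0(V')\oplus K_0(V)$, define a bilinear form and a homomorphism $\psi:\mathsf K\to K_0(E)$ by
\begin{equation}\label{eq:chi}
\begin{aligned}
\chi\big((f',f),(f_1',f_1)\big)&=\chi_{V'}(f',f_1')+\chi_V(f,f_1)-\chi_E(f'|_E,f_1|_E),\\
\psi(f',f)&=f|_E-f'|_E.
\end{aligned}
\end{equation}
Let $\bar\psi:\mathsf K\to\ZZ^2$ be $\psi$ followed by rank and degree, and put $\widetilde\Lambda=\ker\bar\psi$. Then $\psi$ maps $\widetilde\Lambda$ to $J_X$.

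\begin{lemma}\label{lem:lattice}
The form $-\chi$ is symmetric on $\widetilde\Lambda$. The quotient of $\widetilde\Lambda$ by its radical is $\Lambda_X$, and $\psi$ induces $\varphi_X$ on it.
\end{lemma}
\begin{proof}
For $(f',f)\in\widetilde\Lambda$, let $r$ be the common rank, let $c\in M_X$ be given by the first Chern classes, and let $s=r+\ch_2(f')+\ch_2(f)$. The map $(f',f)\mapsto(r,c,s)$ is onto $\Lambda_X$, as one sees from line bundles and points. In the Riemann-Roch expression for \eqref{eq:chi}, the terms involving $K_V$ and $K_{V'}$ cancel against $\chi_E$. What remains is $rs_1+r_1s-c\cdot c_1$. Finally, $\psi(f',f)=\det f|_E-\det f'|_E=\varphi_X(c)$.
\end{proof}

\begin{lemma}\label{lem:necessary}
An equivalence $\Phi:\Perf X\to\Perf Y$ of type II surfaces induces an isometry $g:\Lambda_X\to\Lambda_Y$ and an isomorphism $\alpha:J_X\to J_Y$ with $\varphi_Yg=\alpha\varphi_X$.
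\end{lemma}
\begin{proof}
The topological K-theory of $V$ and $V'$ is even and algebraic. So the Mayer-Vietoris sequence reads
\[
0\to H^1(E,\ZZ)\to\Ktop_0(X)\to\widetilde\Lambda\to0.
\]
By \eqref{eq:ideal}, $\td(X)=\pi'_*\td(V')+\pi_*\td(V)-q_*\td(E)$. The Euler form on $\Ktop_0(X)$ is therefore pulled back from $\chi$, and $\Lambda_X$ is the quotient of $\Ktop_0(X)$ by its radical $I$.

Again by \eqref{eq:ideal}, $H^2(X,\cO_X)=H^1(E,\cO_E)$. Compare the Mayer-Vietoris sequences for $\ZZ$, $\cO$ and $\cO^*$ by means of the exponential sequence. This shows that $p$ is the standard inclusion on $H^1(E,\ZZ)$, and that the induced map
\[
\widetilde\Lambda\to H^1(E,\cO_E)/H^1(E,\ZZ)=J_X
\]
is $\psi$, up to a universal sign. As $\psi$ vanishes on the radical of $\widetilde\Lambda$, we have $p(I)=H^1(E,\ZZ)$. Thus $\pm\varphi_X$ is the map
\[
\Ktop_0(X)/I\to HC_{-2}(\Perf X)/p(I)
\]
induced by $p$. By Lemmas \ref{lem:FM} and \ref{lem:top} this map is preserved by $\Phi$. The map on $HC_{-2}$ is $\CC$-linear, so $\alpha$ is an isomorphism of elliptic curves.
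\end{proof}

\begin{remark}\label{rem:marking}
If $K_V^2\leq0$, then $V$ has a birational morphism to $\PP^2$. Indeed, $V$ maps to a Hirzebruch surface carrying a smooth anticanonical curve, hence to $\mathbb F_0$, $\mathbb F_1$ or $\mathbb F_2$. All the blown-up points lie on that curve, and after the first blowup the surface dominates $\PP^2$. So $V$ is an iterated blowup of $\PP^2$ at $n=9-K_V^2$ points $p_1,\dots,p_n$ of a smooth cubic $E$. We call such a description a \emph{marking}, and write $H,\Gamma_1,\dots,\Gamma_n$ for the total transforms of a line and of the exceptional curves.

In the normal case a marking identifies $M_X$ with the fixed lattice $M=(3H-\sum\Gamma_i)^\perp$. Every homomorphism $\varphi:M\to\Pic^0E$ extends to a degree-preserving map $\Pic V\to\Pic E$, uniquely up to translation of $E$. The images of $H$ and $\Gamma_i$ prescribe the plane embedding and the points $p_i$. So every $\varphi$ is the period of a marked pair $(V,E)$, unique up to isomorphism.
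\end{remark}

\subsection{Preliminaries: The singularity category}
Let $X$ be normal of degree $e$. Put $L=\cO_E(-E)$ and $R=\bigoplus_{j\geq0}H^0(E,L^j)$. The completed local ring of $X$ at the singular point is $\widehat R$ \cite{Sa}. The category $\cC_X=\Db(\widehat R)/\Perf\widehat R$ is the idempotent completion of $\Db(X)/\Perf X$ \cite{Or3}.

We use the following description of $\cC_X$. By Orlov's theorem \cite{Or2}, the functor $B\mapsto\bigoplus_{j\geq1}\bR\Gamma(E,B\otimes L^j)$ identifies $\Db(E)$ with the graded singularity category of $R$. The shift of grading corresponds to $\gamma=T_{\cO_E}\circ(L\otimes-)$. Completion gives a functor $B\mapsto\widehat B$ from $\Db(E)$ to $\cC_X$, with
\begin{equation}\label{eq:orbit}
\Hom(\widehat A,\widehat B)=\bigoplus_{j\in\ZZ}\Hom(A,\gamma^jB);
\end{equation}
see \cite{KMV}. This functor is essentially surjective, because maximal Cohen-Macaulay $\widehat R$-modules are gradable \cite{Kah}. If $B$ is spherical then $\widehat B$ is indecomposable, since a finite-dimensional $\ZZ$-graded algebra with degree zero part $\CC$ is local.

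\begin{lemma}\label{lem:point}
Let $X$ and $Y$ be normal of degree $e\geq6$, let $\Psi:\cC_X\to\cC_Y$ be an equivalence, and let $z\in E$. Then $\Psi(\widehat{\cO_z})\cong\widehat B$ for an object $B$ with $\deg B\equiv\pm1\pmod e$.
\end{lemma}
\begin{proof}
On rank and degree, $\gamma$ acts by
\[
(r,d)\mapsto\big((1-e)r-d,\ er+d\big).
\]
So $\mu=\gamma[-1]$ acts with irrational eigenvalues $\lambda^{\pm1}$, where $\lambda>1$ and $\lambda+\lambda^{-1}=e-2$.

Indecomposable objects of $\Db(E)$ are semistable, and autoequivalences act on their phases by increasing homeomorphisms of $\RR$. Each of $L\otimes-$ and $T_{\cO_E}$ raises phases by an amount in $[0,1)$. Since $\gamma$ has negative eigenvalues, it raises the phase of an eigendirection by an odd integer, and hence by exactly $1$. So $\mu$ fixes these phases. For $B$ indecomposable, the phases of the $\mu^jB$ are therefore bounded. As $j\to-\infty$ they converge to the phase of an irrational direction.

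If $A$ is also indecomposable, it follows that there is an integer $l$ such that $\RHom(A,\mu^jB)$ is concentrated in degree $l$ for all $j\ll0$. Let $a,b\in\ZZ^2$ be the classes of $A,B$. By \eqref{eq:orbit},
\[
\dim\Hom(\widehat A,\widehat B[i])=\sum_j\dim\Hom(A,\mu^jB[i+j])=|\chi(a,\mu^{l-i}b)|\qquad(i\gg0).
\]
Put $Q(b)=\chi(b,\mu b)$. The Cayley-Hamilton theorem gives
\[
\chi(b,\mu^jb)=Q(b)\,\frac{\lambda^j-\lambda^{-j}}{\lambda-\lambda^{-1}} .
\]
Hence the growth of $\dim\Hom(\widehat B,\widehat B[i])$ determines $|Q(b)|$ up to a power of $\lambda$. No nontrivial power of $\lambda$ is rational, so it determines $|Q(b)|$.

The class $b_0=(0,1)$ of $\cO_z$ has $|Q(b_0)|=1$. Write $\Psi(\widehat{\cO_z})\cong\widehat B$ with $B$ indecomposable of class $b$. Then $|Q(b)|=1$ as well. The basis $b_0,\mu b_0$ identifies $\ZZ^2$ with the order $\ZZ[\lambda]$, and $|Q|$ with the absolute value of the norm. The units of this order are the numbers $(x+y\sqrt D)/2$ with $D=(e-2)^2-4$ and $x^2-Dy^2=\pm4$. As $e\geq6$, the only positive solution with $y=1$ is $x=e-2$, so $\lambda$ is the fundamental unit. Thus $b=\pm\gamma^jb_0$ for some $j$. Since $\gamma$ preserves the degree modulo $e$, the lemma follows.
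\end{proof}

\begin{proposition}\label{prop:admissible}
The isometry $g$ of Lemma \ref{lem:necessary} is admissible.
\end{proposition}
\begin{proof}
We may assume that $X$ and $Y$ are normal of degree $e$. Let $g$ act on $\ZZ/e$ by the unit $u$. It preserves the discriminant form, so $u^2=1$. This settles the case $e\leq5$, and we assume $e\geq6$.

The first Chern class, followed by the degree, defines a homomorphism
\[
\cl_X:K_0(\cC_X)\to\operatorname{Cl}(\widehat R)=\Pic(E)/\ZZ L\to\ZZ/e .
\]
For $F\in\Db(V)$ we have $\cl_X(\bR\pi_*F)=c_1(F)\cdot E$. We also have $\cl_X(\widehat B)=\deg B$. It suffices to check this on $\cO_E$ and on points $\cO_z$, which correspond to the maximal ideal and to the rulings of the cone.

For $G\in\Db(X)$, the functor $\RHom(-,G)^\vee:\Perf X\to\Perf\CC$ induces a linear form $\ell_G$ on $\Ktop_0(X)$. If $G=\bR\pi_*F$, then $\ell_G(f',f)=\chi_V(f,F)$. So $\ell_G$ lies in $\Lambda_X^\vee$, and its class in $\ZZ/e$ is $-\cl_X(G)$. The objects $\bR\pi_*F$ generate $K_0(\Db(X))$, so this holds for all $G$. Extend $\Phi$ to $\Db$ by Lemma \ref{lem:FM}, and let $\Psi:\cC_X\to\cC_Y$ be the induced equivalence. From $\ell_{\Phi G}\circ g=\ell_G$ we obtain
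\begin{equation}\label{eq:cl}
\cl_Y(\Psi G)=u\cl_X(G)\qquad\text{for }G\in\Db(X).
\end{equation}

Now consider the homomorphism $B\mapsto\cl_Y(\Psi\widehat B)$ on $K_0(E)$. It kills the divisible group $\Pic^0E$, and it kills $[\cO_E]=[\cO_z]-[\gamma\cO_z]$. It is therefore a multiple of the degree, and by Lemma \ref{lem:point} the multiplier is $\pm1$. So $\cl_Y\circ\Psi=\pm\cl_X$. Taking $G=\bR\pi_*\cO_V(\Gamma_1)$ in \eqref{eq:cl} gives $u=\pm1$.
\end{proof}

\begin{remark}
The restriction is not vacuous. For $e=12$, multiplication by $5$ preserves the discriminant form, so it lifts to an isometry of $\Lambda_X$ by \cite[Theorem 1.14.2]{Ni}. Even when $\varphi_X=0$, no autoequivalence induces such an isometry.
\end{remark}

\subsection{Preliminaries: Perfect complexes by gluing}
Let $\cA_X$ be the dg category of triples $(F',F,a)$, with $F'\in\Db(V')$, $F\in\Db(V)$ and $a:F'|_E\to F|_E$. The complex of morphisms from $(F',F,a)$ to $(F_1',F_1,a_1)$ is the fiber of
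\[
\RHom(F',F_1')\oplus\RHom(F,F_1)\to\RHom(F'|_E,F_1|_E).
\]
Define $\rho:\cA_X\to\Db(E)$ by $\rho(F',F,a)=\cone(a)$. Then $K_0(\cA_X)=\mathsf K$ with Euler form \eqref{eq:chi}, and $\rho$ induces $\psi$.

\begin{lemma}\label{lem:descent}
Pullback to $V'$ and $V$ is an equivalence $\Perf X\cong\ker\rho$.
\end{lemma}
\begin{proof}
Let $\cP$ be the category of triples $(F',F,a)$ in which $F'$ and $F$ are bounded above coherent complexes and $a$ is an isomorphism. The pullback functor $\mathrm D^-(X)\to\cP$ has a right adjoint. It sends a triple to the fiber $G$ of $\pi'_*F'\oplus\bR\pi_*F\to\bR q_*(F|_E)$, which sits in a triangle
\[
\bR\pi_*F(-E)\to G\to\pi'_*F'.
\]
The unit is an isomorphism by \eqref{eq:ideal} and the projection formula. To prove that the two functors are inverse equivalences, it suffices to show that $G=0$ forces the triple to vanish.

If $G=0$, then $\bR\pi_*F(-E)\cong\pi'_*F'[-1]$. So $F$ is supported on $E$, and $F'$ on the image of $E$. Suppose the triple is nonzero. By Nakayama's lemma, the complexes $F$, $F'$ and $F|_E\cong F'|_E$ have their top cohomology in one and the same degree $t$. Put $\mathcal H=\mathcal H^t(F)$. Then
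\[
R^1\pi_*\mathcal H(-E)\cong\pi'_*\mathcal H^t(F')\neq0 .
\]
In the reducible case this is impossible, as $\pi$ is a closed immersion. In the normal case the sheaf $\mathcal H/\mathcal H(-E)$, by which we mean the ordinary restriction of $\mathcal H$ to $E$, is pulled back from a point and so is a trivial bundle. Hence $\mathcal H(-E)$ has a finite filtration whose factors are quotients of sums of the bundles $L^j$ with $j\geq1$. These factors have no $H^1$, which is again a contradiction.

Thus $\mathrm D^-(X)\cong\cP$. A bounded above coherent complex on $X$ is perfect exactly when its derived fibers at closed points are finite-dimensional. This can be tested on $V$ and $V'$, so $\Perf X$ corresponds to $\ker\rho$.
\end{proof}

\begin{proposition}\label{prop:sequence}
Let $(F_i')$ and $(F_j)$ be full exceptional collections on $V'$ and $V$. Then the objects $(F_i'[-1],0,0)$, followed by the objects $(0,F_j,0)$, form a collection in $\cA_X$ adapted to $\rho$. In particular $\Perf X\cong\cK(\mathbf S)$, where $\mathbf S$ consists of the $F_i'|_E$ followed by the $F_j|_E$.
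\end{proposition}
\begin{proof}
The collection is full and exceptional. By the definition of $\cA_X$, the morphisms from $(F_i'[-1],0,0)$ to $(0,F_j,0)$ are $\RHom(F_i'|_E,F_j|_E)$. Since $E$ is anticanonical, Serre duality on $V$ gives triangles
\[
\RHom(F_j,F_i)^\vee[-2]\to\RHom(F_i,F_j)\to\RHom(F_i|_E,F_j|_E).
\]
For $i<j$ the first term vanishes, and for $i=j$ the triangle shows that $F_i|_E$ is spherical. The same applies to $V'$ if it is a surface. If it is a point, its collection restricts to a shift of $\cO_E$. The last statement follows from Lemmas \ref{lem:mutation} and \ref{lem:descent}.
\end{proof}

\begin{remark}\label{rem:flop}
The sequence $\mathbf S$ also determines $(\mathsf K,\chi,\psi)$, and hence the Mukai lattice and the period. This lets us normalize the reducible case.

Suppose that $V'$ is the blowup of a surface $\overline V{}'$ at $z\in E$. By Orlov's blowup formula, a collection on $\overline V{}'$ extends to $V'$ by adding a sheaf on the exceptional curve, either at the beginning or at the end. In both cases the added sheaf restricts to $\cO_z$. So the pairs $(V',V)$ and $(\overline V{}',\operatorname{Bl}_zV)$ give the same sequence $\mathbf S$.

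Now $K_V^2+K_{V'}^2=0$. Exchanging $V$ and $V'$ only changes the sign of the period, so we may suppose that $K_{V'}^2\leq0$. By Remark \ref{rem:marking} we can then move blowups across $E$ until $V'=\PP^2$ and $V$ is a blowup of $\PP^2$ at $18$ points. The new union need not be projective, but we shall use only its sequence.
\end{remark}

\subsection{The Proof of Theorem \ref{thmA}}
It remains to construct equivalences. Fix the kind of surface and, in the normal case, the degree. By Remarks \ref{rem:marking} and \ref{rem:flop}, we take $V$ to be a marked blowup of $\PP^2$ at $n\geq10$ points, and $V'$ to be a point or $\PP^2$. On $V'$ we use the collection $(\cO)$ or $(\cO(-2),\cO(-1),\cO)$. On $V$ we use
\[
(\cO,\ \cO(H),\ \cO(2H),\ \cO_{\Gamma_1},\dots,\cO_{\Gamma_n}).
\]
Let $\mathbf b=(b_1,\dots,b_m)$ be the basis of $\mathsf K$ given by Proposition \ref{prop:sequence}. The data $(\mathsf K,\chi,\bar\psi,\mathbf b)$ and the lattice $\Lambda=U\oplus M$ depend neither on $E$ nor on the points.

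The main step is to allow periods that do not come from any surface. Call a homomorphism $\psi:\mathsf K\to K_0(E)$ a \emph{lift} if it induces $\bar\psi$. Each $\psi(b_i)$ is then the class of a spherical object, and we write $\cK_\psi$ for the category $\cK(\mathbf S)$ of the resulting sequence. For the lift \eqref{eq:chi} attached to $X$, this is $\Perf X$.

\begin{lemma}\label{lem:restriction}
The category $\cK_\psi$ depends only on the restriction $\varphi:\widetilde\Lambda\to\Pic^0E$ of $\psi$.
\end{lemma}
\begin{proof}
The map $\bar\psi$ is onto $\ZZ^2$. So two lifts with the same restriction differ by a map $(r,d)\mapsto r\xi+d\eta$ with $\xi,\eta\in\Pic^0E$. Tensoring by $\xi$ and applying a translation of $E$ carries one sequence to the other, up to even shifts.
\end{proof}

We accordingly write $\cK_\varphi$. Every homomorphism $\varphi:\widetilde\Lambda\to\Pic^0E$ occurs. Let $\Theta$ be the set of isometries $\theta$ of $(\mathsf K,\chi)$ such that
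\begin{enumerate}
\item the basis $\theta\mathbf b$ is mutation equivalent to $\mathbf b$, and
\item $\bar\psi\theta=\tau^k\bar\psi$ for some $k\in\ZZ$, where $\tau(r,d)=(r,d+r)$.
\end{enumerate}
By Remark \ref{rem:numerical} this is a group. It acts on $\widetilde\Lambda$ and on $\Lambda$.

\begin{lemma}\label{lem:invariance}
For every $\varphi$ and every $\theta\in\Theta$ we have $\cK_{\varphi\theta}\cong\cK_\varphi$.
\end{lemma}
\begin{proof}
Choose a lift $\psi$ restricting to $\varphi$. By Lemma \ref{lem:mutation}, $\cK_\psi\cong\cK(\mathbf S')$ for a sequence $\mathbf S'$ of spherical objects with classes $\psi(\theta b_i)$. Tensor this sequence with a line bundle $A$ of degree $-k$. The result is a sequence for the lift $[A]\cdot\psi\theta$. Multiplication by $[A]$ is the identity on $\Pic^0E\subset K_0(E)$, so this lift restricts to $\varphi\theta$.
\end{proof}

Next we show that $\Theta$ is large. For $x\in M$, consider the isometries of $\Lambda$ given by
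\[
\sigma(r,c,s)=(-s,c,-r),\qquad
\exp(x)(r,c,s)=\big(r,\ c+rx,\ s+c\cdot x+rx^2/2\big).
\]

\begin{lemma}\label{lem:generators}
The isometries $\sigma$ and $\exp(x)$, for $x\in M$, are induced by elements of $\Theta$.
\end{lemma}
\begin{proof}
The basis $\mathbf b$ contains the adjacent vectors $b=(-[\cO],0)$ and $b'=(0,[\cO])$, and $\bar\psi(b)=\bar\psi(b')$. For $i<j$ we have $\chi(b_i,b_j)=\chi_E(\bar\psi b_i,\bar\psi b_j)$. It follows that $\chi(b,b')=0$, so exchanging $b$ and $b'$ is a mutation. It also follows that the exchange is an isometry preserving $\bar\psi$. With $o=b'-b$, this isometry is $v\mapsto v-\chi(o,v)o$. The image of $o$ in $\Lambda$ is $(1,0,1)$, so the isometry induces $\sigma$.

Consider now the line bundles $A$ on $V$ such that multiplication by $[A]$ takes the chosen basis of $K_0(V)$ to a mutation equivalent one. They form a subgroup of $\Pic V$. This subgroup contains $H$, because $(\cO(H),\cO(2H),\cO(3H))$ is a mutation of $(\cO,\cO(H),\cO(2H))$ and the classes $[\cO_{\Gamma_j}]$ are fixed.

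It also contains $3H-\Gamma_i$. To see this, note that the classes $[\cO_{\Gamma_j}]$ are mutually orthogonal, so we may move $[\cO_{\Gamma_i}]$ next to the three line bundles. These four classes form an exceptional basis for the blowup of $\PP^2$ at one point. Mutating each of them in turn past the other three multiplies them, up to sign, by the anticanonical bundle $\cO(3H-\Gamma_i)$ of that surface \cite{BP}. The remaining classes $[\cO_{\Gamma_j}]$ are fixed by this bundle.

So the subgroup is all of $\Pic V$, and the same holds for $V'$. Represent $x$ by line bundles on $V'$ and $V$ of the same degree $k$ on $E$. Multiplication by this pair is an isometry of $\mathsf K$ that satisfies both conditions defining $\Theta$, and it induces $\exp(x)$.
\end{proof}

Let $\widetilde{\mathrm O}{}^+(\Lambda)$ be the group of isometries that act trivially on the discriminant group and preserve the orientation of positive $2$-planes. We use the following result, which rests on theorems of Eichler and Kneser.

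\begin{theorem}[{\cite[Proposition 3.4]{GHS}}]\label{thm:GHS}
Let $\Lambda=U\oplus M$ be an even lattice of signature $(2,l)$, where $M$ contains a hyperbolic plane. Suppose that the form has rank at least $6$ modulo $2$ and rank at least $5$ modulo $3$. Then the determinant one subgroup of $\widetilde{\mathrm O}{}^+(\Lambda)$ is generated by the Eichler transvections $\exp(x)$ and $\sigma\exp(x)\sigma$, for $x\in M$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmA}]
Necessity is Lemma \ref{lem:necessary} together with Proposition \ref{prop:admissible}.

Conversely, suppose that $g$ and $\alpha$ are given. After normalizing $X$ and $Y$ as above, we may view $g$ as an isometry of $\Lambda$. Replacing $(g,\alpha)$ by $(-g,-\alpha)$ if necessary, we may assume that $g$ acts trivially on the discriminant group. The isometry $-1_U\oplus1_M$ acts trivially on the discriminant group, preserves $\varphi_X$, and reverses the orientation of positive $2$-planes. So we may also assume that $g\in\widetilde{\mathrm O}{}^+(\Lambda)$. Identify the two elliptic curves by an isomorphism inducing $\alpha$. Then $\varphi_X=\varphi_Yg$.

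Since $n\geq10$, the lattice $M$ contains the orthogonal complement of the canonical class on the blowup of $\PP^2$ at ten points, which is $U\oplus E_8(-1)$. So Theorem \ref{thm:GHS} applies. The reflection $\sigma$ lies in $\widetilde{\mathrm O}{}^+(\Lambda)$ and has determinant $-1$. By Lemma \ref{lem:generators}, $g$ is therefore induced by some $\theta\in\Theta$. Lemma \ref{lem:invariance} now gives
\[
\Perf X\cong\cK_{\varphi_X}=\cK_{\varphi_Y\theta}\cong\cK_{\varphi_Y}\cong\Perf Y.\qedhere
\]
\end{proof}

\subsection{The Proof of Theorem \ref{thmB}}
We prove the three assertions separately.

\begin{lemma}\label{lem:class}
Let $X$ be a normal type II surface and $Y$ a normal projective variety with $\Perf Y\cong\Perf X$. Then $Y$ is a normal type II surface.
\end{lemma}
\begin{proof}
The category $\Perf Y$ has Serre functor $[2]$. By \cite{Ba}, $Y$ is then Gorenstein, so it is a surface with $\omega_Y\cong\cO_Y$. The category $\cC_X$ is generated by the residue field, which is the indecomposable object $\widehat{\cO_E}[1]$. So $\cC_X$ is not a product of two nonzero categories. By Lemma \ref{lem:FM} and \cite{Or3}, $Y$ has exactly one singular point. Let $W\to Y$ be the minimal resolution and $Z$ its reduced exceptional curve.

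By Mayer-Vietoris, $\Ktop_1(X)=0$. Hence $H^3(Y,\QQ)=0$. This group surjects onto $H^3(W,\QQ)$, so $W$ is regular and we have an exact sequence
\[
0\to H^1(Z,\QQ)\to H^2(Y,\QQ)\to H^2(W,\QQ)\to H^2(Z,\QQ).
\]
The intersection form on the components of $Z$ is nondegenerate. By Lemma \ref{lem:top}, the radical of the Euler form on $\Ktop_0(Y)_\QQ$ is therefore $H^1(Z,\QQ)$. Comparing with $X$ gives $b_1(Z)=2$.

In particular the singularity is not a rational double point. So $K_W=-D$, with $D$ an effective divisor whose support is $Z$. By Castelnuovo's criterion $W$ is rational, and $h^1(\cO_Z)\leq h^1(\cO_D)=1$. Together with $b_1(Z)=2$, this forces $Z$ to contain a smooth elliptic curve $C$. On a rational surface $h^0(K_W+C)=h^1(\cO_C)=1$. So $C-D$ is linearly equivalent to an effective divisor, and hence $D=C$.
\end{proof}

\begin{lemma}\label{lem:finite}
A normal type II surface $X$ is derived equivalent to only finitely many normal type II surfaces.
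\end{lemma}
\begin{proof}
Let $\Pi\subset M_\RR$ be the rational polyhedral cone of classes $dH-\sum m_i\Gamma_i$ with
\[
d\geq m_1+m_2+m_3,\qquad m_1\geq\dots\geq m_n\geq0.
\]
Such a class is a nonnegative combination of $H$, $H-\Gamma_1$, $2H-\Gamma_1-\Gamma_2$ and the classes $3H-\Gamma_1-\dots-\Gamma_j$ with $j\geq3$. It meets each of these nonnegatively, since $3d=\sum m_i$. So $\Pi$ lies in the closed positive cone.

Let $Y$ be a partner of $X$, and let $h$ be the pullback of an ample class to its resolution. As $h$ is nef, there is a marking for which $h\in\Pi$ \cite{Ha}. By Theorem \ref{thmA}, after identifying the elliptic curves we have $\varphi_Y=\varphi_Xg$ for an isometry $g:U\oplus M\to\Lambda_X$. By Remark \ref{rem:marking}, $\varphi_Xg$ determines $Y$. Both $g(U)$ and $g(h)$ lie in $N=\ker\varphi_X$, which is a nondegenerate lattice because $X$ is projective.

Let $G\subset\mathrm O(N)$ be the finite index subgroup acting trivially on $N^\vee/N$. Its elements extend to $\Lambda_X$ by the identity on $N^\perp$, and the extensions preserve $\varphi_X$. So we are free to compose $g$ with elements of $G$. There are finitely many $G$-orbits of embeddings $U\hookrightarrow N$, since their complements have fixed rank and discriminant. We may therefore fix $g|_U$.

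Let $P$ be the complement of $g(U)$ in $N$. The stabilizer of $g|_U$ in $G$ has finite index in $\mathrm O(P)$. By reduction theory \cite[Chapter II]{AMRT}, we may assume that $g(h)$ lies in one of finitely many rational polyhedral cones $\Pi'\subset P_\RR$ of vectors of nonnegative square. By the Siegel property, proved in the same place, only finitely many isometries $g:M\to g(U)^\perp$ are such that $g(\Pi)\cap\Pi'$ contains a vector of positive square. This leaves finitely many $Y$.
\end{proof}

\begin{lemma}\label{lem:example}
For every $e\geq1$ there are derived equivalent, non-isomorphic normal type II surfaces of degree $e$ and Picard number one.
\end{lemma}
\begin{proof}
Let $n=9+e$, and consider the following vectors of $M$:
\[
a=nH-3\sum\Gamma_i=3E+eH,\qquad w=\Gamma_1+\Gamma_2-\Gamma_3-\Gamma_4,\qquad h_\pm=4a\pm w.
\]
We have $a\cdot w=0$ and $w^2=-4$. The vectors $h_\pm$ are primitive, and $h_\pm^2=4s$, where $s=4a^2-1>1$ is odd.

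We first show that a period $M\to\Pic^0E$ with kernel $\ZZ h$, for $h=h_\pm$, belongs to a projective surface. Let $(V,E)$ be the pair given by Remark \ref{rem:marking}. The points $p_i$ are distinct, because $\Gamma_i-\Gamma_j$ is not in the kernel. We have $h\cdot\Gamma_i>0$. If $C\neq E$ is the strict transform of a plane curve of degree $d$, then $a\cdot C\geq d$ and $|w\cdot C|\leq2d$, so $h\cdot C>0$. Thus $h$ is nef and big, and $E$ is the only curve orthogonal to it. In particular the stable base locus of $h$ lies in $E$. Moreover $h|_E$ is trivial, and $H^1(V,h-E)=H^1(V,K_V+h)=0$. So $h$ has no base points on $E$. It follows that $h$ is semiample and contracts exactly $E$. The contracted surface has Picard number one.

Choose $E$ such that $\pm1$ are the only automorphisms of $\Pic^0E$, and choose a period $\varphi$ with kernel $\ZZ h_+$. Let $X$ be the corresponding surface. Put $N=U\oplus\ZZ h_+$ and $T=N^\perp\subset M$. The vector $v=(2,h_+,s)\in N$ is isotropic. As $s$ is odd, $v$ pairs to $1$ with some vector of $U$, so it lies in a hyperbolic plane $U'\subset N$. Consider
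\[
g_1=\sigma\circ\exp(-w)\circ\sigma\circ\exp(-2a).
\]
Its four factors send $v$ successively to $(2,w,-1)$, $(1,w,-2)$, $(1,0,0)$ and $(0,0,-1)$. For $x\in T$ we have $x\cdot w=-4x\cdot a$, and the same computation shows that $g_1(x)$ has rank zero and $M$-component
\[
r_w(x)=x+\tfrac12(x\cdot w)w,
\]
where $r_w$ is the rational reflection in $w$. The plane $g_1(U')$ contains $(0,0,1)$, so some $\exp(y)$ carries it to $U$. Put $g=\exp(y)g_1$. Then $g$ is admissible, $g(U')=U$, and $g|_T=r_w|_T$. Since $r_w(h_+)=h_-$, we get $g(N)=U\oplus\ZZ h_-$. So $\varphi g^{-1}$ is the period of a projective surface $Y$ of Picard number one, and $\Perf X\cong\Perf Y$ by Theorem \ref{thmA}.

An isomorphism $X\cong Y$ would give an isometry $f$ of $M$ with $f(h_+)=h_-$ and $\varphi g^{-1}f=\pm\varphi$. Now $g^{-1}f$ preserves $T$, and $\varphi$ is injective on $T$. So $f|_T=\pm r_w|_T$, and $f$ is either $r_w$ or $-r_wr_{h_+}$. For $x=\Gamma_1-\Gamma_5\in M$ we find
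\[
r_w(x)=x-\frac w2,\qquad r_wr_{h_+}(x)=x-\frac w2+\frac{h_-}{2s}.
\]
Neither vector is integral, because $w$ and $h_-$ are primitive and $s>1$. Hence $X\not\cong Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Part (1) follows from Lemmas \ref{lem:class} and \ref{lem:finite}, and the degrees agree by Lemma \ref{lem:necessary}. Part (2) is Lemma \ref{lem:example}.
\end{proof}

\begin{thebibliography}{AMRT10}

\bibitem[AKO06]{AKO}
D.~Auroux, L.~Katzarkov, and D.~Orlov.
Mirror symmetry for del Pezzo surfaces: vanishing cycles and coherent sheaves.
{\em Invent. Math.}, 166:537--582, 2006.

\bibitem[AMRT10]{AMRT}
A.~Ash, D.~Mumford, M.~Rapoport, and Y.-S. Tai.
{\em Smooth compactifications of locally symmetric varieties}.
Cambridge University Press, second edition, 2010.

\bibitem[Ati57]{At}
M.~F. Atiyah.
Vector bundles over an elliptic curve.
{\em Proc. London Math. Soc. (3)}, 7:414--452, 1957.

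\bibitem[Bal11]{Ba}
M.~Ballard.
Derived categories of sheaves on singular schemes with an application to reconstruction.
{\em Adv. Math.}, 227:895--919, 2011.

\bibitem[Bla16]{Bl}
A.~Blanc.
Topological K-theory of complex noncommutative spaces.
{\em Compos. Math.}, 152:489--555, 2016.

\bibitem[BM01]{BM1}
T.~Bridgeland and A.~Maciocia.
Complex surfaces with equivalent derived categories.
{\em Math. Z.}, 236:677--697, 2001.

\bibitem[BM02]{BM2}
T.~Bridgeland and A.~Maciocia.
Fourier-Mukai transforms for K3 and elliptic fibrations.
{\em J. Algebraic Geom.}, 11:629--657, 2002.

\bibitem[BO01]{BO}
A.~Bondal and D.~Orlov.
Reconstruction of a variety from the derived category and groups of autoequivalences.
{\em Compositio Math.}, 125:327--344, 2001.

\bibitem[BP93]{BP}
A.~Bondal and A.~Polishchuk.
Homological properties of associative algebras: the method of helices.
{\em Izv. Ross. Akad. Nauk Ser. Mat.}, 57(2):3--50, 1993.

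\bibitem[Fri84]{Fr}
R.~Friedman.
A new proof of the global Torelli theorem for K3 surfaces.
{\em Ann. of Math. (2)}, 120:237--269, 1984.

\bibitem[GHS09]{GHS}
V.~Gritsenko, K.~Hulek, and G.~K. Sankaran.
Abelianisation of orthogonal groups and the fundamental group of modular varieties.
{\em J. Algebra}, 322:463--478, 2009.

\bibitem[GT24]{GT}
L.~Giovenzana and A.~Thompson.
Degenerations and fibrations of K3 surfaces: lattice polarisations and mirror symmetry.
arXiv:2405.12009, 2024.

\bibitem[Har85]{Ha}
B.~Harbourne.
Complete linear systems on rational surfaces.
{\em Trans. Amer. Math. Soc.}, 289:213--226, 1985.

\bibitem[HK22]{HK}
P.~Hacking and A.~Keating.
Homological mirror symmetry for log Calabi-Yau surfaces.
{\em Geom. Topol.}, 26:3747--3833, 2022.

\bibitem[HT17]{HT}
B.~Hassett and Y.~Tschinkel.
Rational points on K3 surfaces and derived equivalence.
In {\em Brauer groups and obstruction problems}, volume 320 of {\em Progr. Math.} Birkh\"auser, 2017.

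\bibitem[Kah89]{Kah}
C.~Kahn.
Reflexive modules on minimally elliptic singularities.
{\em Math. Ann.}, 285:141--160, 1989.

\bibitem[Kaw02]{Kaw}
Y.~Kawamata.
$D$-equivalence and $K$-equivalence.
{\em J. Differential Geom.}, 61:147--171, 2002.

\bibitem[KL15]{KL}
A.~Kuznetsov and V.~Lunts.
Categorical resolutions of irrational singularities.
{\em Int. Math. Res. Not.}, (13):4536--4625, 2015.

\bibitem[KMV11]{KMV}
B.~Keller, D.~Murfet, and M.~Van den Bergh.
On two examples by Iyama and Yoshino.
{\em Compos. Math.}, 147:591--612, 2011.

\bibitem[Kon26]{Ko}
A.~Konovalov.
Du Bois cohomology of noncommutative spaces and the Hodge numbers invariance conjecture for singular varieties.
arXiv:2611.01508, 2026.

\bibitem[LO10]{LO}
V.~Lunts and D.~Orlov.
Uniqueness of enhancement for triangulated categories.
{\em J. Amer. Math. Soc.}, 23:853--908, 2010.

\bibitem[Muk87]{Mu}
S.~Mukai.
On the moduli space of bundles on K3 surfaces. I.
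In {\em Vector bundles on algebraic varieties (Bombay, 1984)}, pages 341--413. Tata Inst. Fund. Res., 1987.

\bibitem[Nik79]{Ni}
V.~V. Nikulin.
Integral symmetric bilinear forms and some of their geometric applications.
{\em Izv. Akad. Nauk SSSR Ser. Mat.}, 43:111--177, 1979.

\bibitem[Orl97]{Or1}
D.~Orlov.
Equivalences of derived categories and K3 surfaces.
{\em J. Math. Sci.}, 84:1361--1381, 1997.

\bibitem[Orl09]{Or2}
D.~Orlov.
Derived categories of coherent sheaves and triangulated categories of singularities.
In {\em Algebra, arithmetic, and geometry, Vol. II}, volume 270 of {\em Progr. Math.}, pages 503--531. Birkh\"auser, 2009.

\bibitem[Orl11]{Or3}
D.~Orlov.
Formal completions and idempotent completions of triangulated categories of singularities.
{\em Adv. Math.}, 226:206--217, 2011.

\bibitem[Per22]{Pe}
A.~Perry.
The integral Hodge conjecture for two-dimensional Calabi-Yau categories.
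{\em Compos. Math.}, 158:287--333, 2022.

\bibitem[Pin74]{Pi}
H.~Pinkham.
{\em Deformations of algebraic varieties with $G_m$ action}.
Ast\'erisque 20, 1974.

\bibitem[Sai74]{Sa}
K.~Saito.
Einfach-elliptische Singularit\"aten.
{\em Invent. Math.}, 23:289--325, 1974.

\bibitem[Sei08]{Se}
P.~Seidel.
{\em Fukaya categories and Picard-Lefschetz theory}.
European Mathematical Society, 2008.

\bibitem[Spe20]{Sp}
D.~Spence.
Reconstruction of projective curves from the derived category.
arXiv preprint, 2020.

\bibitem[Wei97]{We}
C.~Weibel.
The Hodge filtration and cyclic homology.
{\em K-Theory}, 12:145--164, 1997.

\end{thebibliography}

\end{document}
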